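\documentclass[a4paper, 12pt]{amsart}

\usepackage{amssymb, hyperref}
\usepackage[left=2cm,right=2cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\go}{G^{(0)}}
\newcommand{\wh}{\widehat}

\title{Orbit equivalence of purely infinite ample groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B05, 37A20, 46L05}
\keywords{Groupoid; orbit equivalence; Kirchberg algebra}

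\begin{document}

\begin{abstract}
We classify, up to topological orbit equivalence, the purely infinite, strongly effective,
continuously hyperfinite ample groupoids with compact unit space. The lattice of open
invariant sets is a complete invariant. So two amenable groupoids $G$ and $H$ of this kind
are orbit equivalent if and only if $C^*(G)\otimes\OO_2\cong C^*(H)\otimes\OO_2$. In
particular, the principal ample groupoids of finite dynamic asymptotic dimension that model
unital Kirchberg algebras all have the same underlying equivalence relation.
\end{abstract}

\maketitle

\section{Introduction}

Brown, Clark, Sierakowski and Sims showed in \cite{BCSS} that many Kirchberg algebras are
the $C^*$-algebras of principal ample groupoids. Such a model has two ingredients: an
equivalence relation on a totally disconnected space, and a topology on that relation. In
this paper we determine, for a large class of purely infinite groupoids, exactly how much of
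the $C^*$-algebra is recorded by the relation. It records the ideal lattice and nothing else.

The existence of principal models is now well understood. Evington and Sibbel found ample
ones for the Cuntz algebras $\OO_k$ with $k$ finite \cite{ES1}, and then \'etale ones for
all UCT Kirchberg algebras \cite{ES2}. Much less is known about how different models are
related. In the stably finite case there is the theory of topological orbit equivalence,
which classifies minimal AF relations and free minimal Cantor actions of $\ZZ^d$ by their
invariant measures \cite{GPS95, GMPS10}. Without invariant measures, there are uniqueness
theorems for hyperfinite relations up to Borel isomorphism \cite{DJK}, and for minimal
systems modulo meagre sets \cite{SWW}. Neither produces a homeomorphism. If the orbit cocycles
are required to be continuous, then $K$-theory is an invariant; see \cite{MM} for shifts of
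finite type. We know of no published classification of purely infinite groupoids up to
topological orbit equivalence, even for irreducible shifts of finite type.

Our main theorem, Theorem~\ref{thm:main}, gives such a classification, and does not assume
minimality. It concerns purely infinite, strongly effective ample groupoids with compact
unit space that are \emph{continuously hyperfinite}. For a principal groupoid this last
condition says that it is an increasing union of compact subgroupoids, which need not be
open. It holds for principal groupoids of finite dynamic asymptotic dimension and for the
groupoid of any local homeomorphism. We prove that every isomorphism between the lattices of
open invariant sets of two such groupoids is induced by an orbit equivalence. This is a
dynamical counterpart of Kirchberg's classification of $\OO_2$-stable $C^*$-algebras
\cite{Kirchberg, Gabe}. For amenable groupoids the two theorems together say that $G$ and $H$
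are orbit equivalent precisely when $C^*(G)\otimes\OO_2\cong C^*(H)\otimes\OO_2$. We do not
know whether every amenable principal ample groupoid is continuously hyperfinite (see
Remark~\ref{rmk:hyp}).

The established way to build an orbit equivalence is to find an AF subrelation that differs
from the given relation only on a null set, and then to apply an absorption theorem
\cite{GPS04, GMPS08, Matui08}. This cannot work directly for a purely infinite groupoid,
because every invariant probability measure of the subrelation is concentrated on the set
where the two relations differ. Our approach is to use two AF relations on the same space,
whose invariant measures live on disjoint sets. We place the first inside the groupoid in
such a way that the discrepancy is null for the second. We then arrange that the second lies
inside the groupoid too, and use it to absorb the discrepancy.

\smallskip

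Section~\ref{sec:prelims} contains background. In Section~\ref{sec:hyp} we characterise
continuous hyperfiniteness, and show that it gives embeddings into AF relations that respect
the open invariant sets. In Section~\ref{sec:model} we construct the pair of relations just
described. Section~\ref{sec:absorb} contains an absorption theorem for nonminimal AF
relations, with no \'etaleness hypothesis on the set being absorbed. Pure infiniteness enters
in Section~\ref{sec:realise}, where we place the first relation inside a given groupoid. We
assemble these results in Section~\ref{sec: main}.

The final two sections give examples. In Section~\ref{sec:sft} we show that one-sided shifts
of finite type satisfying Condition~(K) are classified up to orbit equivalence by the
partially ordered sets of their irreducible components. In Section~\ref{sec:kirchberg} we
return to principal models of Kirchberg algebras. We show that those of finite dynamic
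asymptotic dimension, including the unital models built from Bratteli diagrams in
\cite{BCSS}, are all obtained by retopologising the orbit relation of the one-sided
$2$-shift.

\section{Preliminaries}\label{sec:prelims}

\subsection{Groupoids and equivalence relations}

Unless stated otherwise, a \emph{groupoid} is second countable, Hausdorff and ample, with
nonempty compact unit space. We fix compatible metrics on unit spaces. A \emph{bisection} is
compact and open, and we regard it as a homeomorphism from its source to its range. A map
between subsets of $\go$ is \emph{local} if it agrees with a bisection near each point.

For an equivalence relation $R$, we write $[x]_R$ for a class, $[Y]_R$ for the saturation of
a set $Y$, and $R|Y$ for the restriction to $Y$. We write $R\vee S$ for the equivalence
relation generated by $R$ and $S$, where $S$ is a relation or a partially defined map. An
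\emph{embedding} of $R$ in $S$ is a continuous injection $\iota$ such that $(x,y)\in R$ if and
only if $(\iota(x),\iota(y))\in S$. An \emph{isomorphism} is an embedding that is a
surjective homeomorphism. A \emph{transversal} is a set that meets each class at most once.

The orbit relation of $G$ is $R_G:=\{(r(g),s(g)):g\in G\}$. An \emph{orbit equivalence} from
$G$ to $H$ is an isomorphism of $R_G$ onto $R_H$.

Following \cite{Matui15}, $G$ is \emph{purely infinite} if for every clopen $U\subseteq\go$
there are two bisections with source $U$ and with disjoint ranges contained in $U$. It is
\emph{strongly effective} if the units with trivial isotropy are dense in every closed
invariant subset of $\go$. Principal groupoids are strongly effective.

We define
\[
    L(G):=\{[U]:U\subseteq\go\text{ is clopen}\}.
\]
This countable set is closed under finite unions, and consists of the compact elements of
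the lattice of open invariant sets. So isomorphisms of these lattices correspond to order
isomorphisms $L(G)\cong L(H)$. By compactness,
\begin{equation}\label{eq:dist}
\text{if $\ell\subseteq\ell_1\cup\dots\cup\ell_k$ in $L(G)$, then
$\ell=\ell'_1\cup\dots\cup\ell'_k$ for some $\ell'_i\subseteq\ell_i$ in $L(G)$.}
\end{equation}
When $L(G)$ and $L(H)$ have both been identified with an ordered set $L$, we use the same
letter for corresponding elements. A map $\phi$ from a subset of $\go$ to $H^{(0)}$
\emph{respects $L$} if $x\in\ell\iff\phi(x)\in\ell$ for all $\ell\in L$. A subset $V$ of $U$
is \emph{full} in $U$ if $[V]=[U]$.

\subsection{Castles and AF relations}

A \emph{castle} for $R$ is a finite partition of the space into nonempty clopen
\emph{levels}, grouped into \emph{towers}, together with homeomorphisms $t_{CD}:D\to C$ for
levels $C,D$ in the same tower. We require that these maps have graphs in $R$ and satisfy
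$t_{CD}t_{DD'}=t_{CD'}$. Their graphs form the \emph{relation} of the castle. One castle
\emph{refines} another if each level of the latter is a union of levels of the former, and
each map of the latter is a union of maps of the former.

We often choose one level, the \emph{base}, in each tower. The castle maps then give a
\emph{projection} $p$ onto the union of the bases. Refinements correspond to castles on the
union of the bases in which each level lies in a single base. To \emph{cut} a castle is to
refine it by partitioning its bases.

A groupoid is \emph{AF} if it is principal and is an increasing union of compact open
subgroupoids; all such subgroupoids are taken to contain the unit space. We identify an AF
groupoid with its orbit relation, and the maps of its castles will always be bisections.
Each compact open subgroupoid is the relation of a castle, which can be chosen to refine any
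finite number of castles whose relations it contains. So there is a refining sequence of
castles whose levels form a basis and whose relations exhaust the groupoid. We call such a
sequence \emph{exhaustive}. The AF relations are the tail-equivalence relations of Bratteli
diagrams, and an open subgroupoid containing the units is again AF; see
\cite[Section~3]{GPS04}.

The next lemma is essentially due to Bratteli and Elliott \cite{BE}.

\begin{lem}\label{lem:AF}
For every groupoid $G$ there is an AF relation $B$ with $L(B)\cong L(G)$.
\end{lem}
\begin{proof}
We build a Bratteli diagram whose vertices $v$ carry labels $\ell_v\in L(G)$. The root has
label $\go$, each label is the union of the labels of its children, and vertices with empty
label are discarded. We add levels so as to carry out all of the following countably many
tasks.

Given $\ell\in L(G)$, use \eqref{eq:dist} to write $\ell=\bigcup_u\ell'_u$ with
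$\ell'_u\subseteq\ell_u$, where $u$ runs over the last level. Give each $u$ two children,
labelled $\ell_u$ and $\ell'_u$.

Given vertices with $\ell_v\subseteq\ell_{v_1}\cup\dots\cup\ell_{v_k}$, let $I$ be the set of
descendants of $v$ in the last level, and $J$ the set of descendants there of the $v_i$. For
$u\in I$ write $\ell_u=\bigcup_{w\in J}\ell_{uw}$ with $\ell_{uw}\subseteq\ell_w$, and give
$u$ and $w$ a common child labelled $\ell_{uw}$. Give each $u\notin I$ a child labelled
$\ell_u$. Now every path through $v$ is tail equivalent to a path through some $v_i$.

If $U$ is a union of cylinders of length $n$, let $\ell(U)$ be the union of the labels of
their terminal vertices. This does not depend on $n$, and $U\subseteq[V]$ implies
$\ell(U)\subseteq\ell(V)$ by compactness. The tasks of the second kind give the converse, and
those of the first kind show that every $\ell\in L(G)$ occurs.
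\end{proof}

\subsection{Product relations}

Let $\Omega=\prod_{n\ge0}\Omega_n$, where the $\Omega_n$ are finite sets with at least two
elements. Let $E_k$ be the relation of agreement from position $k$ onwards. We call
$E=\bigcup_kE_k$ a \emph{product relation}. It is minimal and AF. \emph{Null} refers to the
uniform product measure $\mu$; closed null sets are nowhere dense. If $N$ is closed and is
null or nowhere dense, then so is each $[N]_{E_k}$. We write $\Delta$ for the equality
relation.

\begin{lem}\label{lem:code}
Let $E$ and $E'$ be product relations on $\Omega$ and $\Omega'$, and let $N\subseteq\Omega$
be closed and nowhere dense. There is an embedding of the relation $E'\times\Delta$ on
$\Omega'\times\{0,1\}^\NN$ in $E$ whose range is null and disjoint from $[N]$.
\end{lem}
\begin{proof}
Since $[N]_{E_k}$ misses a cylinder, there is a word starting at position $k$ that no point
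of $N$ has in that position. So we can divide $\NN$ into consecutive nonempty intervals
$I_0,J_0,I_1,J_1,\dots$ such that some word $w_n$ on $I_n$ is not the restriction of a point
of $N$, and each $J_n$ is as long as we please. Send $(x,t)$ to the sequence that has $w_n$ on
$I_n$ and an injective code for $(x_n,t_0,\dots,t_n)$ on $J_n$.
\end{proof}

\section{Continuously hyperfinite groupoids}\label{sec:hyp}

We say that $G$ is \emph{continuously hyperfinite} if $R_G$ embeds in a product relation.
Embeddings of this kind were constructed for shift actions in \cite{BJ, GJ}. The property is
invariant under orbit equivalence, holds for AF relations, and passes to products.

We call a sequence of local maps $s_n:\go\to\go$ \emph{merging} if for each $(x,y)\in R_G$
we have $s_n(x)=s_n(y)$ for all large $n$. A map $\go\to\go$ is \emph{almost local} if $\go$
is a countable union of closed sets on each of which the map agrees with a bisection.

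\begin{lem}\label{lem:guess}
Let $\Phi_1,\Phi_2,\dots$ be almost local. Suppose that for each $(x,y)\in R_G$ there is $n$
with $\Phi_n\cdots\Phi_1(x)=\Phi_n\cdots\Phi_1(y)$. Then $G$ has a merging sequence.
\end{lem}
\begin{proof}
Suppose that $\Phi_n$ agrees with the bisection $g_i$ on the closed set $C_i$, where
$\bigcup_iC_i=\go$. Choose clopen sets $C_{i,k}$ in the source of $g_i$ that decrease to
$C_i$. Put $\Phi_{n,k}(x)=g_i(x)$ for the least $i\le k$ with $x\in C_{i,k}$, and
$\Phi_{n,k}(x)=x$ if there is no such $i$. Then $\Phi_{n,k}$ is local, and for each $x$ we
have $\Phi_{n,k}(x)=\Phi_n(x)$ for large $k$.

Let $s_k=\Phi_{k,k}\cdots\Phi_{1,k}$. If $\Phi_n\cdots\Phi_1$ identifies $x$ and $y$, then so
does $\Phi_{n,k}\cdots\Phi_{1,k}$ for large $k$, and hence so does $s_k$.
\end{proof}

\begin{prp}\label{prp:hyp}
Let $G$ be a groupoid. The following are equivalent:
\begin{enumerate}
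\item $G$ is continuously hyperfinite;
\item $R_G$ is an increasing union of equivalence relations $F_n$ that are closed in
    $\go\times\go$ and in which the diagonal is open;
\item $G$ has a merging sequence.
\end{enumerate}
If $G$ is principal, they hold if and only if $G$ is an increasing union of compact
subgroupoids.
\end{prp}
\begin{proof}
(1)$\implies$(2): Pull back the relations $E_n$.

(2)$\implies$(3): Regard $\go$ as a subset of $\mathbb R$. The classes of $F_n$ are finite;
let $\Phi_n(x)=\min[x]_{F_n}$. The range of $\Phi_n$ is open, because its complement is a
projection of the compact set $\{(x,y)\in F_n:y<x\}$. For a bisection $g$, we have
$g(x)=\Phi_n(x)$ exactly when $(x,g(x))\in F_n$ and $g(x)$ lies in this range. So the set of
such $x$ is $F_\sigma$, and $\Phi_n$ is almost local. Since $\Phi_n\cdots\Phi_1=\Phi_n$,
Lemma~\ref{lem:guess} applies.

(3)$\implies$(1): We may assume that $s_0=\id$. Write $x_n=s_n(x)$. There is a finite set
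$S_n$ of local maps $\go\to\go$ such that for each $x$ we have $x_n=g(x_{n+1})$ for some
$g\in S_n$. For $g,h\in S_n$, write the open set $\{z:g(z)\ne h(z)\}$ as a disjoint union of
clopen sets $D(n,g,h,m)$, $m\ge n$. By compactness there are clopen partitions $\Pp_m$ so
fine that whenever $z,z'$ lie in the same cell of $\Pp_m$:
\begin{itemize}
\item[(i)] $d(g(z),g(z'))<2^{-m}$ for all $k<m$ and $g\in S_k\cdots S_{m-1}$; and
\item[(ii)] if $z\in D(n,g,h,m)$, then $g(z')$ and $h(z)$ lie in different cells of $\Pp_m$.
\end{itemize}
Write $\Pp_m(z)$ for the cell containing $z$. Let $c_m(x)$ be the set of triples
$(n,\Pp_m(x_n),\Pp_m(x_{n+1}))$ such that either $n=m$, or $n<m$ and $x_{n+1}$ lies in some
$D(n,g,h,m)$. Each $c_m$ is locally constant. We claim that $x\mapsto(c_m(x))_m$ is an
embedding.

If $(x,y)\in R_G$, then $x_n=y_n$ for all but finitely many $n$. Each $n$ appears in only
finitely many of the $c_m(x)$ and $c_m(y)$. So $c_m(x)=c_m(y)$ for large $m$.

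Conversely, suppose that $c_m(x)=c_m(y)$ for all $m\ge k$. Fix $n\ge k$, and write
$x_n=g(x_{n+1})$ and $y_n=h(y_{n+1})$ with $g,h\in S_n$. If $g(y_{n+1})\ne y_n$, then
$y_{n+1}\in D(n,g,h,m)$ for some $m\ge n$, and (ii) contradicts $c_m(x)=c_m(y)$. So
$y_n=g(y_{n+1})$ as well. Since $\Pp_m(x_m)=\Pp_m(y_m)$, it follows from (i) that
$d(x_k,y_k)<2^{-m}$ for all $m>k$. Thus $x_k=y_k$, and $(x,y)\in R_G$. The case $k=0$ gives
injectivity.

Finally, let $G$ be principal. An increasing sequence of compact subgroupoids with union $G$
gives~(2). Given~(3), the sets $\{g:s_k(r(g))=s_k(s(g))\}$ are compact open subgroupoids.
Their intersections over $k\ge n$ are compact and increase to $G$.
\end{proof}

The groupoid of a local homeomorphism $\sigma$ of a compact, metrisable, totally disconnected
space $X$ is $G_\sigma=\{(x,m-n,y):\sigma^m(x)=\sigma^n(y)\}$. When $\sigma$ is the shift on
$\{0,1\}^\NN$ we write $G_2$ for $G_\sigma$. This is the usual model for $\OO_2$. It is
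minimal, purely infinite and strongly effective.

\begin{lem}\label{lem:DR}
Every groupoid of the form $G_\sigma$ is continuously hyperfinite.
\end{lem}
\begin{proof}
Enumerate the pairs $(U_n,i_n)$ with $U_n$ clopen, $i_n\ge1$ and
$U_n\cap\sigma^{i_n}(U_n)=\emptyset$. Put $M_0=X$ and
$M_n=M_{n-1}\setminus(U_n\cap\sigma^{-i_n}(M_{n-1}))$. If $x$ is removed at step $n$, then
$\sigma^{i_n}(x)\in M_n$. So each $M_n$ meets every forward orbit, while $Y=\bigcap_nM_n$
meets each forward orbit in at most one point.

Let $e_n(x)$ be the first of $x,\sigma(x),\dots$ to lie in $M_n$. Put $\Phi_n(x)=e_n(x)$ if
$e_n(x)\notin Y$, and $\Phi_n(x)=e_n(\sigma(e_n(x)))$ otherwise. These maps are almost local.
By Lemma~\ref{lem:guess} it suffices to show that some $\Phi_n\cdots\Phi_1$ identifies $x$ and
$\sigma(x)$.

If the forward orbit of $x$ is finite, then for large $n$ it meets $M_n$ in just one point,
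and $\Phi_n$ is constant on it. Otherwise $\Phi_n$ sends each point of this orbit to its
first iterate in $M_n\setminus Y$, so $\Phi_n\cdots\Phi_1=\Phi_n$ on the orbit. For large $n$
we have $x\notin M_n\setminus Y$, and hence $\Phi_n(x)=\Phi_n(\sigma(x))$.
\end{proof}

We will need embeddings that keep track of invariant sets.

\begin{ntn}\label{ntn}
Let $B$ be an AF relation on a space $X_B$, and let $E$ be a product relation on $\Omega$. We
write $A=B\times E$, which is an AF relation on $X=X_B\times\Omega$. Since $E$ is minimal,
the open $A$-invariant sets have the form $U\times\Omega$, and we identify $L(A)$ with
$L:=L(B)$. Two points of $X$ lie in the same members of $L$ exactly when they have the same
orbit closure.

For a subset $N$ of $\Omega$ and a map $\kappa$ defined on such a subset, we write
$\wh N=X_B\times N$ and $\wh\kappa=\id\times\kappa$. Note that
$[\wh N]_A=X_B\times[N]_E$. A subset of $X$ is \emph{thin} if it is closed and its projection
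to $\Omega$ is null.
\end{ntn}

\begin{prp}\label{prp:lift}
Let $G$ be continuously hyperfinite, and identify $L(G)$ with $L$ by an order isomorphism.
Let $N\subseteq\Omega$ be closed and nowhere dense. Then there is an embedding of $R_G$ in
$A$ that respects $L$ and has thin range disjoint from $[\wh N]$.
\end{prp}
\begin{proof}
It suffices to find a continuous $\lambda:\go\to X_B$ that respects $L$ and carries $R_G$
into $B$, because Lemma~\ref{lem:code} then supplies the second coordinate.

Present $B$ by a Bratteli diagram. For a vertex $v$, let $\ell_v\in L$ be the saturation of
the set of paths through $v$; it is the union of the $\ell_w$ over the children $w$ of $v$.
We claim that if $z\in\go$ lies in $\ell_{v_1},\dots,\ell_{v_k}$ and in an open invariant set
$O$, then at every sufficiently deep level there is a common descendant $w$ of the $v_i$ with
$z\in\ell_w\subseteq O$. Indeed, choose $\ell\in L$ with
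$z\in\ell\subseteq O\cap\bigcap_i\ell_{v_i}$, and write $\ell=[U]$ with $U\subseteq X_B$
clopen. By compactness, for large $m$ the level-$m$ vertices $w$ of paths in $U$ descend from
every $v_i$, and the corresponding $\ell_w$ have union $\ell$. This proves the claim.

Pull back the relations $E_n$ along an embedding of $R_G$ in a product relation, to get
relations $F_n$. Their classes are finite, and every neighbourhood of an $F_n$-class contains
an $F_n$-invariant clopen neighbourhood. Let $U_1,U_2,\dots$ be the clopen subsets of $\go$.
We construct locally constant, $F_n$-invariant maps $v_n$ from $\go$ to successively deeper
levels, starting with the root, such that for $n\ge1$ the vertex $w=v_n(z)$ satisfies
\begin{equation}\label{eq:lift}
z\in\ell_w,\quad w\text{ descends from }v_{n-1}(z),\quad\text{and}\quad
\ell_w\subseteq[U_i]\text{ whenever }i\le n\text{ and }z\in U_i.
\end{equation}
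For fixed $w$, this is an open condition on $z$. By the claim, for each $F_n$-class and each
sufficiently deep level, some $w$ at that level satisfies it on the whole class. Any $w$ that
works on a class has a child that does so too. So by compactness one level serves all
classes, and we can define $v_n$ on a partition into $F_n$-invariant clopen sets.

Fix a path from each vertex to each of its descendants, and use these to form a path
$\lambda(z)$ through all of the $v_n(z)$. Then $\lambda$ is continuous and carries each $F_n$
into $B$. If $z\in[U_i]$, then $\ell_{v_n(z)}\subseteq[U_i]$ for large $n$, so
$\lambda(z)\in[U_i]$. If $\lambda(z)\in\ell$, then $\ell_{v_n(z)}\subseteq\ell$ for large
$n$, so $z\in\ell$.
\end{proof}

\section{A pair of product relations}\label{sec:model}

We now construct a relation that can be obtained from a product relation in two different
ways. In each case the extra identifications take place on a set that is null for the other
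product structure.

\begin{prp}\label{prp:model}
There is a Cantor set $\Omega$ with two product structures, giving product relations
$E^a,E^b$ and measures $\mu_a,\mu_b$, and for $c\in\{a,b\}$ there are closed nowhere dense
sets $Y_c\subseteq P_c$ and $Z_c$ and a homeomorphism $\kappa_c:Y_c\to Z_c$, such that the
following hold. Put $F_c=P_c\cup Z_c$.
\begin{enumerate}
\item\label{it:join} $E^a\vee\kappa_a=E^b\vee\kappa_b$.
\item The set $F_c$ has the same saturation $S_c$ for $E^a$ and for $E^b$, and
    $S_a\cap S_b=\emptyset$.
\item\label{it:conull} The set $[P_c]_{E^c}$ is $\mu_c$-conull and disjoint from $Z_c$.
\item\label{it:kappa} The map $\kappa_c$ is an embedding of $E^c|Y_c$ in $E^c$.
\end{enumerate}
\end{prp}
\begin{proof}
Let $q_n=3^n+2$, so that $q_{n+1}=3q_n-4$. Let $\Omega$ be the space of infinite paths from
level $0$ in the diagram that has two vertices $a,b$ at each level, and whose incidence
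matrix from level $n-1$ to level $n$ is
\[
M_n=\begin{pmatrix}2&1\\1&q_n\end{pmatrix}\text{ for odd $n$,}\qquad
M_n=\begin{pmatrix}q_n&1\\1&2\end{pmatrix}\text{ for even $n$.}
\]
Let $C$ be its tail-equivalence relation, and let $P_c$ be the set of paths that always stay
at $c$.

For odd $n$,
\[
M_nM_{n+1}=\begin{pmatrix}6q_n-7&4\\4q_n-4&2q_n+1\end{pmatrix}.
\]
Both rows have sum $t_n:=6q_n-3$, and the first row minus the second is $d_n(1,-1)$, where
$d_n:=2q_n-3$. So for even $m<m'$, the incidence matrix from level $m$ to level $m'$ has row
sums $t=\prod t_n$ and row difference $d(1,-1)$, where $d=\prod d_n$ and the products are
over odd $n$ between $m$ and $m'$.

In this block of levels, there are $\prod2q_n\ge d$ paths that stay at $b$. Call a path in
the block a \emph{detour} if it begins $a\to b\to a$ and then stays at $a$. Since
$2q_{n+1}\ge3d_n$, there are at least $3^{(m'-m)/2-1}d/d_{m+1}$ detours, and this exceeds $d$
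when $m'$ is large. So we can divide the diagram into consecutive blocks of even length at
least $4$, each containing at least $d$ detours.

In each block, pair $d$ paths that stay at $b$ with $d$ detours. By the formula for the row
difference, the remaining paths from $b$ can be paired with the remaining paths from $a$ so
that paired paths end at the same vertex. Regard the $t$ pairs as letters, and call the first
$d$ of them \emph{special}. An infinite path is determined by its initial vertex and its
letters, and these can be chosen freely. This defines a product structure on $\Omega$, with
relation $E^a\supseteq C$ and measure $\mu_a$.

Let $Y_b$ and $Z_b$ be the sets of paths starting at $b$ and at $a$ respectively, all of
whose letters are special. Let $\kappa_b:Y_b\to Z_b$ preserve letters. If two paths
eventually have the same letters, then they are $C$-equivalent unless those letters are
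eventually special and the paths read them from different vertices. Hence
$E^a=C\vee\kappa_b$. Also $\kappa_b$ carries $C|Y_b$ onto $C|Z_b$, and
\[
\mu_a(P_a)=\frac12\prod_{n\text{ odd}}\frac{2q_{n+1}}{t_n}
    =\frac12\prod_{n\text{ odd}}\Big(1-\frac5{t_n}\Big)>0.
\]

Repeat this with $a$ and $b$ interchanged, using blocks between odd levels. The initial
coordinate is now the first edge of the path; in defining $Y_a$ and $Z_a$ we fix a first edge
from $a$ to $a$ and from $b$ to $b$ respectively. We obtain $E^b=C\vee\kappa_a$ and
$\mu_b(P_b)>0$. This proves~(1).

The sets $P_a,P_b,Z_a,Z_b$ have pairwise disjoint $C$-saturations, because a path in $Z_b$
visits $b$ infinitely often but never twice in succession, and visits $a$ twice in succession
infinitely often; and symmetrically for $Z_a$. Since $C$ is minimal, the four sets are nowhere
dense. Each $\kappa_c$ has domain and range in $F_c$, so (2) holds with $S_c=[F_c]_C$.
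Moreover $E^c$ agrees with $C$ on $S_c$. This gives~(4) and, with the zero--one law,~(3).
\end{proof}

We write $E^*$ for the relation in Proposition~\ref{prp:model}(\ref{it:join}).

\section{Absorbing relations on thin sets}\label{sec:absorb}

For minimal relations, results like our first lemma appear in \cite[Lemma~4.15]{GPS04} and in
Melleray and Robert's pointed version of Krieger's theorem \cite{MR}. The proof is the same
kind of back-and-forth argument.

\begin{lem}\label{lem:extend}
Let $R$ be an AF relation. Let $\phi:Y\to Y'$ be a homeomorphism between closed transversals
such that $y$ and $\phi(y)$ always have the same orbit closure. Let $F$ be a closed set
disjoint from $[Y\cup Y']$. Then $\phi$ extends to an automorphism of $R$ that fixes $F$
pointwise and preserves every open invariant set.
\end{lem}
\begin{proof}
Let $\Gamma$ be the group of bisections whose source and range are the whole space and that
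fix $F$ pointwise. Suppose that $\Kk'$ is a castle refining $\Kk$, that $Z$ is a closed
transversal disjoint from $[F]$, and that $\psi$ is a continuous map on $Z$ such that
$\psi(z)\in\overline{[z]}$ and $\psi(z)$ lies in the same level of $\Kk$ as $z$. We claim that
some $u\in\Gamma$ preserves the levels of $\Kk$, commutes with its maps, and puts each $u(z)$
in the same level of $\Kk'$ as $\psi(z)$.

By compactness there is a local map $g$ on $Z$ with $g(z)$ in the $\Kk'$-level of $\psi(z)$.
Let $p$ be the projection of $\Kk$. Since $Z$ is a transversal, $p(z)\mapsto p(g(z))$ is a
well-defined injective local map on $p(Z)$, and it preserves each base. So it extends to a
bisection $w:U\to U'$ that preserves each base, with $U\cup U'$ disjoint from $p(F)$. Since
$w$ lies in a compact open subgroupoid, its partial orbits have bounded length. Closing each
of them up into a cycle extends $w$ to a bisection from $U\cup U'$ onto itself. Extend this by
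the identity to the bases, and then equivariantly to all levels. This proves the claim.

We now construct $\theta_n\in\Gamma$ and castles $\Kk_n$ such that $\theta_n(y)$ and $\phi(y)$
lie in the same level of $\Kk'_n:=\theta_n(\Kk_n)$ for all $y\in Y$. Start with the identity
and the trivial castle, and fix an exhaustive sequence. For even $n$, let $\Kk'_{n+1}$ refine
both $\Kk'_n$ and the $n$th castle of this sequence. Apply the claim to $Z=\theta_n(Y)$ and
$\psi=\phi\theta_n^{-1}$, and put $\theta_{n+1}=u\theta_n$ and
$\Kk_{n+1}=\theta_{n+1}^{-1}(\Kk'_{n+1})$. For odd $n$, do the same with $\phi^{-1}$,
$\theta_n^{-1}$ and $\Kk_n$ in place of $\phi$, $\theta_n$ and $\Kk'_n$.

For $m\ge n$, the maps $\theta_m$ and $\theta_n$ have the same effect on the levels and maps
of $\Kk_n$. Both $(\Kk_n)$ and $(\Kk'_n)$ are exhaustive. So the $\theta_n$ converge to an
automorphism $\theta$ of $R$ that extends $\phi$ and fixes $F$. For a level $D$ of $\Kk_n$ we
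have $[\theta(D)]=[\theta_n(D)]=[D]$, so $\theta$ preserves every open invariant set.
\end{proof}

For the rest of the section we use Notation~\ref{ntn}. We can turn a thin set into a
transversal by breaking the orbits that meet it.

\begin{lem}\label{lem:break}
Let $Z\subseteq X$ be thin. There is an AF relation $A'\subseteq A$, with the same orbit
closures as $A$, such that $Z$ is a transversal for $A'$ and $A=A'\vee A|Z$.
\end{lem}
\begin{proof}
We may assume that $Z\ne\emptyset$. Let $N$ be its projection to $\Omega$. Write
$B=\bigcup_nB_n$ as an increasing union of compact open subgroupoids with $B_0$ trivial. We
choose $0=k_0<k_1<\cdots$ inductively and put $A_n=B_n\times E_{k_n}$.

Call a word on $[k_n,k_{n+1})$ \emph{occupied} if it is the restriction of a point of $N$,
and \emph{free} otherwise. We apply the same terms to the points and the $A_n$-classes that
carry the word. Free classes miss $Z$. Let $h_n$ bound the sizes of the $A_n$-classes. Since
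$[N]_{E_{k_n}}$ is closed and null, we can choose $k_{n+1}$ so that there are at least $h_n$
times as many free words as occupied ones.

Inside each $A_{n+1}$-class, we assign to every $A_n$-class an occupied point, so that:
\begin{itemize}
\item[(i)] the induced map on the occupied $A_n$-classes is a single cycle; and
\item[(ii)] each occupied point $(x,\omega)$ is assigned to some free class of the form
    $[x]_{B_n}\times[\omega']_{E_{k_n}}$.
\end{itemize}
The choice of $k_{n+1}$ makes (ii) possible. By making these choices tower by tower in a
castle for $A_{n+1}$, we obtain a local map $\pi_n:X\to X$ that is constant on $A_n$-classes.

Let $A'_n$ be generated by the pairs $(x,\pi_i(x))$ with $i<n$ and $x\notin[Z]_{A_i}$. This
is an open subgroupoid of $A_n$. We claim that every $A_n$-class missing $Z$ is an
$A'_n$-class, and that every other $A'_n$-class contains exactly one point of $Z$. This is
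clear for $n=0$. To pass from $A'_n$ to $A'_{n+1}$, we attach each $A_n$-class missing $Z$ to
its assigned point. In an $A_{n+1}$-class missing $Z$, this connects everything, by~(i). In
one that meets $Z$, the cycle passes through an $A_n$-class meeting $Z$, and no attachment
starts at such a class. So the attachments form a forest whose roots are the $A'_n$-classes
of the points of $Z$. This proves the claim.

So $A'=\bigcup_nA'_n$ is AF, has $Z$ as a transversal, and satisfies $A=A'\vee A|Z$. By~(ii),
the $A'$-class of $(x,\omega)\in Z$ contains a set $[x]_{B_n}\times[\omega']_{E_{k_n}}$ for
every $n$, so it is dense in $\overline{[x]_B}\times\Omega$. All other $A'$-classes are
$A$-classes.
\end{proof}

The next proof uses the device, familiar from \cite{GPS04, GMPS08, Matui08}, of absorbing a
relation into an infinite sequence of copies of itself.

\begin{prp}\label{prp:absorb}
Let $K$ be an equivalence relation on a thin set $Z\subseteq X$, and let $\iota$ be an
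embedding of $K$ in $A$ that respects $L$ and has thin range. Let $T\subseteq\Omega$ be closed
and nowhere dense, with $Z\cup\iota(Z)$ disjoint from $[\wh T]$. Then there are an
equivalence relation $A'$ with $A=A'\vee A|Z$, and a homeomorphism $\theta$ of $X$ respecting
$L$, such that
\[
\theta(A'\vee K)=A,\qquad\theta|_Z=\iota\qquad\text{and}\qquad\theta|_{\wh T}=\id.
\]
In particular, if $K\supseteq A|Z$, then $\theta(A\vee K)=A$.
\end{prp}
\begin{proof}
Let $N$ be the union of $T$ with the projections of $Z$ and $\iota(Z)$, and let
$\overline\NN=\NN\cup\{\infty\}$. Embed $\overline\NN\times\{0,1\}$ in $\{0,1\}^\NN$. Then
Lemma~\ref{lem:code} gives embeddings $e_{m,i}$ of $E$ in itself, depending continuously on
$(m,i)\in\overline\NN\times\{0,1\}$. Their ranges have pairwise disjoint saturations, and the
union of the ranges is closed, null and disjoint from $[N]$.

First suppose that $[Z]\cap\iota(Z)=\emptyset$. Define maps on $Z$ by $\alpha_0=\id$ and
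$\beta_0=\iota$, and by $\alpha_m=\wh e_{m,0}|_Z$ and $\beta_m=\wh e_{m,1}\circ\iota$ for
$1\le m\le\infty$. The $\alpha_m$ are embeddings of $A|Z$ and the $\beta_m$ are embeddings of
$K$. They respect $L$, their ranges have pairwise disjoint saturations, and the union $Y$ of
their ranges is thin. Define a homeomorphism $\phi$ of $Y$ by
\[
\phi\alpha_0=\beta_0,\qquad\phi\alpha_{m+1}=\alpha_m,\qquad\phi\beta_m=\beta_{m+1}
    \qquad(m\in\overline\NN),
\]
where $\infty+1=\infty$. It respects $L$, and carries $K\cup A|(Y\setminus Z)$ onto $A|Y$.

Apply Lemma~\ref{lem:break} to $Y$ to obtain an AF relation $A''$. By Lemma~\ref{lem:extend},
$\phi$ extends to an automorphism $\theta$ of $A''$ that respects $L$ and fixes $\wh T$
pointwise. Put $A'=A''\vee A|(Y\setminus Z)$. Then $A'\vee A|Z=A$ and
$\theta(A'\vee K)=A''\vee A|Y=A$.

In general, put $\iota'=\wh e_{0,0}\circ\iota$. The case just treated applies to
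$(Z,K,\iota')$, giving $A'$ and $\theta_1$. It also applies to
$(\iota(Z),A|\iota(Z),\iota'\iota^{-1})$, giving an automorphism $\theta_2$ of $A$. Take
$\theta=\theta_2^{-1}\theta_1$.
\end{proof}

\section{Realising an AF relation inside a purely infinite groupoid}\label{sec:realise}

Throughout this section, $G$ is purely infinite and strongly effective. We do not assume that
it is continuously hyperfinite.

Clopen sets with the same saturation need not be related by a bisection, so we use a slightly
larger class of maps. Call a closed set $Z\subseteq\go$ \emph{negligible} if $U\setminus Z$ is
full in $U$ for every clopen $U$. Equivalently, $Z\cap Y$ is nowhere dense in $Y$ for every
closed invariant $Y$. A homeomorphism between clopen subsets of $\go$ is \emph{admissible} if
its graph lies in $R_G$ and it is local outside a negligible set. Negligible sets are
preserved by finite unions and by admissible maps. So inverses and composites of admissible
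maps are admissible.

If $\gamma$ is admissible, then the boundary of its fixed-point set $\Fix(\gamma)$ is
negligible. This is because a boundary point at which $\gamma$ is local has nontrivial
isotropy, and $G$ is strongly effective.

Part~(3) of the next lemma is a purely infinite analogue of a result of Glasner and Weiss
\cite[Proposition~2.6]{GW}.

\begin{lem}\label{lem:pi}
Let $U,V\subseteq\go$ be clopen.
\begin{enumerate}
\item If $V\subseteq[U]$, then some bisection maps $V$ into $U$.
\item If $[U]=\ell_1\cup\dots\cup\ell_k$ in $L(G)$, then there is a clopen partition
    $U=\bigsqcup_iU_i$ with $[U_i]=\ell_i$.
\item If $[U]=[V]$, then there is an admissible map from $U$ onto $V$.
\end{enumerate}
\end{lem}
\begin{proof}
By pure infiniteness, $U$ contains any finite number of disjoint copies of itself. With
compactness this gives~(1). It also gives disjoint clopen subsets of $U$ with saturations
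$\ell_i$. The rest of $U$ is covered by the open sets $\ell_i$, so it can be distributed among
these subsets, giving~(2).

For~(3), choose a bisection $g_1$ mapping $V$ into $U$. Given $g_n$, partition $g_n(V)$ into
clopen cells of diameter less than $2^{-n}$. Choose bisections $t_0,t_1$ with source $g_n(V)$
and disjoint ranges that map each cell into itself, and put $f_n=t_0g_n$ and
$g_{n+1}=t_1g_n$. The clopen sets $f_n(V)$ are disjoint, and $f_{n+1}f_n^{-1}$ moves points by
less than $2^{1-n}$.

Define $\psi$ on the formal disjoint union $U\sqcup V$ to be $f_1$ on $V$, $f_{n+1}f_n^{-1}$
on each $f_n(V)\subseteq U$, and the identity elsewhere. This is an orbit-preserving
homeomorphism onto $U$, and it is local outside $Z=\bigcap_ng_n(V)$. The set $Z$ is
negligible, since the map $t_0$ of stage $n$ moves each of its points out of $Z$ by less than
$2^{-n}$. By symmetry there is a similar map $\psi'$ from $U\sqcup V$ onto $V$, and
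$\psi'\psi^{-1}$ is admissible.
\end{proof}

For a set $S$ of partially defined maps, we write $SV$ for the union of the images of $V$.

\begin{lem}\label{lem:marker}
Let $U_1,\dots,U_k$ be disjoint clopen sets, and let $S$ be a finite set of admissible maps
containing the identity. There is a clopen $V\subseteq\bigcup_iU_i$ such that
\begin{enumerate}
\item $U_i\cap V$ and $U_i\setminus SV$ are full in $U_i$ for each $i$; and
\item if $\gamma(x)=\gamma'(y)$ with $\gamma,\gamma'\in S$ and $x,y\in V$, then $x=y$ and
    $\gamma=\gamma'$ near $x$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S'$ be a finite symmetric set of admissible maps. Say that a clopen set $V$ is
\emph{$S'$-separated} if no $\gamma\in S'$ maps a point of $V$ to a different point of $V$,
and $V$ misses the boundary of each $\Fix(\gamma)$.

Every clopen $U$ has a full $S'$-separated subset. Indeed, by compactness it has a full
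clopen subset missing these negligible boundaries, and this subset can be partitioned into
small $S'$-separated sets $D_1,\dots,D_m$. Put $W_0=\emptyset$ and
$W_j=W_{j-1}\cup(D_j\setminus S'W_{j-1})$. Then $W_m$ is as required.

Put $S''=S^{-1}S$. We claim that for any clopen $D$, if $S'$ is large enough then
$D\setminus S''V$ is full in $D$ for every $S'$-separated $V$. Choose $|S''|+1$ bisections
$t_j$ mapping $D$ into itself with disjoint ranges, and let $S'$ contain all
$\gamma^{-1}t_it_j^{-1}\gamma'$ with $\gamma,\gamma'\in S''$. Suppose that $x\in D$ and that
$t_j(x)=\gamma_j(v_j)$ with $\gamma_j\in S''$ and $v_j\in V$ for every $j$. Then the $v_j$
coincide. So two of the $t_j(x)$ coincide, which is impossible.

We can therefore choose successively $S''$-separated full subsets $V_i$ of
$U_i\setminus S''(V_1\cup\dots\cup V_{i-1})$ such that each
$U_j\setminus S''(V_1\cup\dots\cup V_i)$ remains full in $U_j$. Take $V=\bigcup_iV_i$.
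\end{proof}

We also need to cut clopen subsets of the space $X$ of Notation~\ref{ntn}. Given finitely many
of them, choose $r$ such that each is a union of rectangles $U\times O$ with $O$ a cylinder of
length $r$. Call a clopen set $O'\subseteq\Omega$ \emph{$r$-dense} if it meets every such
cylinder. Since $E$ is minimal, $C\cap\wh{O'}$ is then full in each of the given sets $C$.

\begin{lem}\label{lem:cut}
Let $C\subseteq X$ be clopen.
\begin{enumerate}
\item If $[C]=\ell_1\cup\dots\cup\ell_k$ in $L$, then there is a clopen partition
    $C=\bigsqcup_iC_i$ with $[C_i]=\ell_i$.
\item If $N\subseteq\Omega$ is closed and nowhere dense, then $C$ is the disjoint union of
    two full clopen subsets, one of which contains $C\cap\wh N$.
\end{enumerate}
\end{lem}
\begin{proof}
By compactness, each $\ell_i$ is the saturation of a clopen subset of $C$. Make these subsets
disjoint by intersecting them with $\wh O_1,\dots,\wh O_k$, where the $O_i$ are disjoint and
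$r$-dense for a large $r$. Distributing the rest of $C$ gives~(1). For~(2), use an $r$-dense
set that misses $N$ and has $r$-dense complement.
\end{proof}

\begin{prp}\label{prp:realise}
Identify $L(G)$ with $L$ by an order isomorphism. Let $P,T\subseteq\Omega$ be closed and
nowhere dense, with $T$ null and $[P]\cap[T]=\emptyset$. Then there is a homeomorphism
$h:X\to\go$ respecting $L$ such that the relation $R=h^{-1}(R_G)$ has the following
properties:
\begin{enumerate}
\item $A\subseteq R$;
\item there is an $F_\sigma$ set $\Sigma$, disjoint from $[\wh T]_A$, such that $[x]_R=[x]_A$
    for all $x\notin\Sigma$; and
\item there is a continuous injection $f:\wh P\to X\setminus[\wh P]_A$ with graph in $R$.
\end{enumerate}
\end{prp}
\begin{proof}
By a \emph{matching} we mean a castle for $A$, a castle of admissible maps for $R_G$, and a
bijection $C\mapsto C'$ between their levels that preserves towers and satisfies $[C]=[C']$.
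We denote corresponding bases by $U_j$ and $U'_j$, and the projections by $p$ and $p'$. We
\emph{extend} a matching by giving a matching of castles on $\bigcup_jU_j$ and
$\bigcup_jU'_j$ in which the levels in $U_j$ correspond to the levels in $U'_j$.

By Lemma~\ref{lem:pi}(2) and~(3), any refinement of the castle in $X$ is part of an
extension. By Lemma~\ref{lem:cut}(1), so is any cutting of the castle in $\go$. For a
bisection $g$, let $S(g)$ be the finite set of admissible maps $t_{U'_kC'}\,g\,t_{D'U'_j}$
that $g$ induces between subsets of the bases.

Partition $\go$ into full clopen sets $C'_0,C'_1$, and fix a bisection $g_0$ mapping $\go$
into $C'_0$. Partition $X$ into full clopen sets $C_0,C_1$ with $\wh P\subseteq C_1$. This is
a matching whose towers have one level each, and it satisfies
\begin{equation}\label{eq:star}
g_0(C')\cap D'=\emptyset\quad\text{whenever $C$ meets $\wh P$ and the tower of $D$ meets
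$\wh P$.}
\end{equation}
Enumerate the bisections of $G$ as $g_1,g_2,\dots$, enumerate the clopen subsets of $\go$, and
fix an exhaustive sequence $(\Kk_n)$ for $A$. At stage $n$ we extend the matching three times,
preserving~\eqref{eq:star}.

\smallskip
\emph{Step 1.} Cut the castle in $\go$ so that the $n$th clopen set is a union of levels, and
match this cutting. Cutting preserves~\eqref{eq:star}.

\smallskip
\emph{Step 2.} We make the castle in $X$ refine $\Kk_n$. Choose a compact open subgroupoid
$A_0$ of $A$ that contains the relations of the current castle and of $\Kk_n$. Apply
Lemma~\ref{lem:marker} to the $U'_j$ and $S=\{\id\}\cup S(g_0)$ to obtain $V'$. Put
\[
W'_j=\begin{cases}U'_j\cap V'&\text{if the tower of $U_j$ meets $\wh P$,}\\
    U'_j\setminus SV'&\text{otherwise.}\end{cases}
\]
Both $W'_j$ and its complement are full in $U'_j$. By Lemma~\ref{lem:cut}(2), we can match
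this cutting with sets $W_j\supseteq U_j\cap[\wh P]_{A_0}$. Now refine further to a castle in
$X$ that has relation $A_0$ and refines $\Kk_n$, and match it.

Let $C$ and $D$ be new levels as in~\eqref{eq:star}, and keep the notation $p'$ for the old
projection. Since $D$ meets $[\wh P]_{A_0}$, we have $p'(D')\subseteq W'_j$ for some $j$.
Similarly $p'(C')\subseteq V'$, so $p'(g_0(C'))\subseteq SV'$. By~\eqref{eq:star} for the old
matching, $p'(g_0(C'))$ also misses every $U'_k$ such that the tower of $U_k$ meets $\wh P$.
So it misses $W'_j$ in both cases, and \eqref{eq:star} is preserved.

\smallskip
\emph{Step 3.} Put $T_n=[T]_{E_n}$. We arrange that the castle contains $g_1,\dots,g_n$ on a
neighbourhood of $\wh T_n$. Apply Lemma~\ref{lem:marker} to the current bases and
$S=\{\id\}\cup S(g_1)\cup\dots\cup S(g_n)$ to obtain $V'$.

By part~(2) of that lemma, we can partition $V'$ into clopen sets $V'_\alpha$ such that each
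$\gamma\in S$ is either nowhere defined on $V'_\alpha$ or maps all of it into one base, and
any two of these maps agree on $V'_\alpha$ or have disjoint ranges. For each $\alpha$, the
distinct sets $\gamma(V'_\alpha)$ form a tower, and these towers are disjoint. Together with
the full sets $U'_j\setminus SV'$, taken as towers with one level, they form a castle on the
bases. The relation of the resulting refinement contains $(x,g_i(x))$ whenever $1\le i\le n$,
$p'(x)\in V'$ and $g_i(x)$ is defined.

We must match this castle in $X$. Let $N_T$ and $N_P$ be the projections to $\Omega$ of
$p(\wh T_n)$ and $p(\wh P)$. They are disjoint, closed and nowhere dense, and $N_T$ is null.
Since $V'\cap U'_j$ is full in $U'_j$, we can partition each $U_j$ into sets $C_\alpha$ with
$[C_\alpha]=[V'_\alpha]$, indexed by the $V'_\alpha\subseteq U'_j$.

Consider a level $\gamma(V'_\alpha)\ne V'_\alpha$, contained in $U'_k$ say. Then
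$C_\alpha\subseteq[U_k]$. So $C_\alpha$ is a finite disjoint union of rectangles $U\times O$,
for each of which there are a bisection $u$ of $B$ and a cylinder $O'$ with
$u(U)\times O'\subseteq U_k$. Do this for every such level. Shrink the finitely many cylinders
$O'$ so that they are pairwise disjoint, miss $N_T\cup N_P$, and miss two disjoint $r$-dense
sets $O_1,O_2\subseteq\Omega\setminus(N_T\cup N_P)$. Here $r$ is chosen for the sets
$C_\alpha$.

Let $O_0$ be the union of a small clopen neighbourhood of $N_T$ and a small $r$-dense subset
of $O_1$. We can assume that $O_0$ misses $N_P$, $O_2$ and all the $O'$, and that
$\mu(O_0)<\mu(O')$ for each $O'$. By counting cylinders, for each $O'$ there is then a
bisection $v$ of $E$ mapping $O_0$ into $O'$.

Put $V_\alpha=C_\alpha\cap\wh O_0$, so that $[V_\alpha]=[V'_\alpha]$. For each level
$\gamma(V'_\alpha)$ as above, the maps $u\times v$ combine to a bisection from $V_\alpha$ into
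$U_k$. The ranges of these bisections are disjoint from one another and from the $V_\alpha$,
so they give the required towers. What is left of $U_j$ contains $U_j\cap\wh O_2$ and so is
full. We have thus extended the matching, with
\begin{equation}\label{eq:cover}
\textstyle p(\wh T_n)\subseteq\bigcup_\alpha V_\alpha.
\end{equation}
The towers over the $V_\alpha$ miss $p(\wh P)$, and there are no other new identifications. So
\eqref{eq:star} is preserved.

\smallskip
The levels of all these castles generate the clopen sets on both sides. So there is a
homeomorphism $h$ with $h(C)=C'$ for every level $C$, and it intertwines the castle maps. It
respects $L$ because $[C]=[C']$. Step~2 gives~(1).

For $i\ge1$, let $\Sigma_i$ be the complement of the union over the stages $n\ge i$ of the
clopen sets $p^{-1}(\bigcup_\alpha V_\alpha)$ of Step~3. It is closed, and misses $[\wh T]_A$
by~\eqref{eq:cover}. If $x\notin\Sigma_i$, then $h^{-1}g_ih(x)\in[x]_A$ whenever it is
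defined. So $\Sigma=\bigcup_i\Sigma_i$ satisfies~(2).

Finally, \eqref{eq:star} shows that $h^{-1}g_0h(\wh P)$ misses the saturation of $\wh P$ by
each of our castles. So $f=h^{-1}g_0h|_{\wh P}$ satisfies~(3).
\end{proof}

\section{The classification}\label{sec: main}

We now apply the absorption result twice, once for each of the product relations of
Section~\ref{sec:model}.

\begin{prp}\label{prp:standard}
Let $G$ be purely infinite, strongly effective and continuously hyperfinite. Let $B$ be an AF
relation, and identify $L(G)$ with $L=L(B)$ by an order isomorphism. Then there is an
isomorphism of $R_G$ onto $B\times E^*$ that respects $L$.
\end{prp}
\begin{proof}
Use the notation of Proposition~\ref{prp:model}, and put $A^c=B\times E^c$. Then
\[
B\times E^*=A^a\vee\wh\kappa_a=A^b\vee\wh\kappa_b.
\]
Apply Proposition~\ref{prp:realise} with $E=E^a$, $P=P_a$ and $T=F_b$, to obtain
$R\supseteq A^a$, $\Sigma$ and $f$. Since $\Sigma$ misses $\wh S_b$, the set $\wh S_b$ is
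$R$-invariant.

We first move $f$ onto $\wh\kappa_a$. Let $Z=f(\wh Y_a)$, let $K\subseteq R$ be the image of
$A^a|\wh Y_a$ under $f$, and let $\iota=\wh\kappa_af^{-1}$. By
Proposition~\ref{prp:model}(\ref{it:kappa}), $\iota$ is an embedding of $K$ in $A^a$, and it
respects $L$ because $f$ has graph in $R$. The sets $Z$ and $\iota(Z)=\wh Z_a$ miss the
$A^a$-saturation of $\wh P_a\cup\wh F_b$. So they are thin for $\mu_a$, by
Proposition~\ref{prp:model}(\ref{it:conull}).

Proposition~\ref{prp:absorb}, with $T=P_a\cup F_b$, now gives $A'$ and $\theta$. Put
$R_1=\theta(R)$. Since $A'\vee K\subseteq R$, we have $A^a\subseteq R_1$. For $y\in\wh Y_a$,
the map $\theta$ carries $(y,f(y))$ to $(y,\wh\kappa_a(y))$. Hence
\[
B\times E^*\subseteq R_1.
\]
The relations $A'\vee K$ and $A^a$ have the same classes outside $[Z]_{A^a}$. It follows that
$\theta(\wh S_b)=\wh S_b$, and that $[x]_{R_1}=[x]_{A^a}$ for all $x$ outside the $F_\sigma$
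set $\Sigma'=\theta(\Sigma\cup[Z]_{A^a})$, which misses $\wh S_b$.

We now pass to the second product structure. The projection of $\Sigma'$ to $\Omega$ is a
union of closed sets $N_1,N_2,\dots$ that miss $S_b$. Fix $\omega\notin S_b$. Let $N'_k$ be
obtained from $N_k$ by replacing the first $k$ coordinates of each point by those of $\omega$.
Then $N=\{\omega\}\cup\bigcup_kN'_k$ is closed and misses $S_b$, so it is $\mu_b$-null. Also
$\Sigma'\subseteq[\wh N]_{A^b}$.

Put $K_1=R_1|\wh N$, which contains $A^b|\wh N$. Two points that are related by $R_1$ but not
by $A^a$ both lie in $\Sigma'$. Therefore
\[
R_1=A^b\vee K_1\vee\wh\kappa_b.
\]
Since $R_1$ is isomorphic to $R_G$ by a map respecting $L$, Proposition~\ref{prp:lift} gives
an embedding of $K_1$ in $A^b$ that respects $L$ and has thin range disjoint from $\wh S_b$.
So Proposition~\ref{prp:absorb}, with $T=F_b$, gives a homeomorphism $\theta_1$ that respects
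$L$, carries $A^b\vee K_1$ onto $A^b$, and fixes $\wh F_b$ pointwise. The domain and range of
$\wh\kappa_b$ lie in $\wh F_b$, so $\theta_1(R_1)=A^b\vee\wh\kappa_b=B\times E^*$.
\end{proof}

This brings us to the main theorem.

\begin{thm}\label{thm:main}
Let $G$ and $H$ be second-countable, Hausdorff, ample groupoids with compact unit spaces, and
suppose that both are purely infinite and strongly effective.
\begin{enumerate}
\item The groupoid $G$ is continuously hyperfinite if and only if it is orbit equivalent to
    $B\times G_2$ for some AF groupoid $B$. If $G$ is minimal, this holds if and only if $G$
    is orbit equivalent to $G_2$.
\item If $G$ and $H$ are continuously hyperfinite, then every isomorphism between their
    lattices of open invariant sets is induced by an orbit equivalence.
\item If $G$ and $H$ are amenable and continuously hyperfinite, then the following are
    equivalent:
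    \begin{enumerate}
    \item $G$ and $H$ are orbit equivalent;
    \item $C^*(G)$ and $C^*(H)$ have isomorphic ideal lattices;
    \item $C^*(G)\otimes\OO_2\cong C^*(H)\otimes\OO_2$.
    \end{enumerate}
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{lem:DR} and Proposition~\ref{prp:standard} with $B$ a point, $R_{G_2}$ is
isomorphic to $E^*$. So if $G$ is continuously hyperfinite, then Lemma~\ref{lem:AF} and
Proposition~\ref{prp:standard} show that it is orbit equivalent to $B\times G_2$, where $B$
can be taken to be a point if $G$ is minimal. Conversely, $B\times G_2$ is a product of
continuously hyperfinite groupoids. This proves~(1).

For~(2), use the given isomorphism to identify $L(G)$ and $L(H)$ with the same $L(B)$, and
apply Proposition~\ref{prp:standard} to each.

For~(3), note first that an orbit equivalence preserves open invariant sets. The
$C^*$-algebra of an amenable groupoid is nuclear \cite[Corollary~6.2.14]{ADR}. If the groupoid
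is also strongly effective, then its ideal lattice is isomorphic to the lattice of open
invariant sets \cite[Corollary~5.9]{BCFS}. So (2) shows that (a) and (b) are equivalent.
Tensoring with $\OO_2$ does not change the ideal lattice. By Kirchberg's theorem
\cite{Kirchberg, Gabe}, two separable, nuclear, unital, $\OO_2$-stable $C^*$-algebras are
isomorphic if and only if their ideal lattices are. So (b) and (c) are equivalent.
\end{proof}

\begin{rmk}\label{rmk:hyp}
Continuous hyperfiniteness cannot simply be dropped from~(2). The product of $G_2$ with the
action of the free group $\mathbb F_2$ on its profinite completion is minimal, purely infinite
and strongly effective, but its orbit relation is not even Borel hyperfinite. We do not know
whether the hypothesis is redundant for amenable principal groupoids. That is a topological
form of the problem of whether amenable Borel equivalence relations are hyperfinite; see
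\cite{CJMST} for the case of group actions.
\end{rmk}

\section{Examples from shifts of finite type}\label{sec:sft}

Let $\Lambda$ be a finite directed graph in which an infinite path starts at every vertex. Its
groupoid $G_\Lambda$ is the groupoid of the shift on the space of infinite paths. By a
\emph{component} we mean a strongly connected component that contains an edge. Components are
partially ordered by the existence of paths between them. The graph satisfies
\emph{Condition~(K)} if no component consists of a single cycle.

\begin{thm}\label{thm:sft}
Suppose that $\Lambda$ and $\Lambda'$ satisfy Condition~(K). Then $G_\Lambda$ and
$G_{\Lambda'}$ are orbit equivalent if and only if the graphs have isomorphic partially
ordered sets of components. Any finite product of groupoids of strongly connected graphs
satisfying Condition~(K) is orbit equivalent to $G_2$.
\end{thm}
\begin{proof}
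Every clopen set is a finite disjoint union of cylinders of paths that end in a component. At
each vertex of a component there are two distinct first-return paths, and these give two
disjoint copies of such a cylinder inside itself. So $G_\Lambda$ is purely infinite. Each
infinite path eventually stays in one component, and is a limit of paths that eventually stay
in the same component and are not eventually periodic. These lie in its orbit closure, so
$G_\Lambda$ is strongly effective. It is continuously hyperfinite by Lemma~\ref{lem:DR}.

The saturation of the cylinder of a path ending in a component $C$ is the set of infinite
paths that eventually stay in a component accessible from $C$. These saturations are the
join-irreducible elements of the finite distributive lattice $L(G_\Lambda)$. So the lattice
and the ordered set of components determine each other, and the first statement follows from
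Theorem~\ref{thm:main}(2).

A product as in the second statement is minimal, purely infinite, strongly effective and
continuously hyperfinite. So Theorem~\ref{thm:main}(1) applies.
\end{proof}

For example, the standard groupoids of the Cuntz algebras $\OO_k$, $2\le k<\infty$, are all
orbit equivalent, although their $C^*$-algebras are pairwise nonisomorphic.

\section{Examples from principal models of Kirchberg algebras}\label{sec:kirchberg}

Recall from \cite{GWY} that $G$ has \emph{dynamic asymptotic dimension} at most $d$ if for
every compact open $K\subseteq G$ there is a clopen partition $U_0,\dots,U_d$ of $\go$ such
that each $K|U_i$ generates a relatively compact subgroupoid. These subgroupoids are then
compact and open.

\begin{thm}\label{thm:kirchberg}
Let $G$ be a principal groupoid such that $C^*_r(G)$ is a Kirchberg algebra. Then $G$ is orbit
equivalent to $G_2$ if and only if it is an increasing union of compact subgroupoids. This
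holds whenever $G$ has finite dynamic asymptotic dimension.
\end{thm}

The proof needs one more lemma. It is a continuous version of the theorem from \cite{CJMST}
that finite Borel asymptotic dimension implies hyperfiniteness, and the idea of passing
through a subrelation of finite index comes from there.

\begin{lem}\label{lem:dad}
A principal groupoid of finite dynamic asymptotic dimension is continuously hyperfinite.
\end{lem}
\begin{proof}
Let $d$ be the dimension, let $(K_n)$ be compact open sets increasing to $G$, and regard $\go$
as a subset of $\mathbb R$. Given a compact open $K$, take the subgroupoids generated by the
$K|U_i$ as above, and send each unit to the least point of its class. This is a local map,
and it takes at most $d+1$ values on any set whose points are pairwise joined by $K$.

So we can choose local maps $\sigma_n$ inductively such that
$\tau_n=\sigma_n\cdots\sigma_1$ takes at most $d+1$ values on any set whose points are
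pairwise joined by $K_n$. The relations $H_n=\{(x,y):\tau_n(x)=\tau_n(y)\}$ are increasing
compact open subgroupoids, and each orbit of $G$ contains at most $d+1$ classes of
$H=\bigcup_nH_n$.

For a finite subset $T$ of an orbit, put
\[
\Phi_n(T)=\big[T\cup(K_nT\setminus[T]_H)\big]_{H_n},
\]
and let $T_n(x)=\Phi_n\cdots\Phi_1(\{x\})$. For large $m$, the set $T_m(x)$ meets every
$H$-class in the orbit of $x$, and then $T_n(x)=[T_m(x)]_{H_n}$ for $n\ge m$. So if $x$ and
$y$ lie in the same orbit, then $T_n(x)=T_n(y)$ for some $n$.

Define $\Phi_{n,k}$ by the same formula with $H_k$ in place of $H$. For fixed $n$ and $T$ we
have $\Phi_{n,k}(T)=\Phi_n(T)$ for large $k$. Since $G$ is principal, the maps
$s_k(x)=\min\Phi_{k,k}\cdots\Phi_{1,k}(\{x\})$ are local. As in Lemma~\ref{lem:guess}, they
form a merging sequence, so Proposition~\ref{prp:hyp} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kirchberg}]
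Since $C^*_r(G)$ is nuclear, simple and traceless, $G$ is amenable
\cite[Corollary~6.2.14]{ADR}, is minimal, and has no invariant probability measure. In
particular $\go$ is a Cantor set. Elek and Tim\'ar prove that a minimal, principal, amenable
ample groupoid on the Cantor set with no invariant probability measure is purely infinite
\cite[Theorem~1]{ET}. The result now follows from Theorem~\ref{thm:main}(1),
Proposition~\ref{prp:hyp} and Lemma~\ref{lem:dad}.
\end{proof}

We finish by applying this to the twisted products of \cite{BCSS}.

\begin{cor}
Let $D\ne\ZZ$ be a countable simple dimension group, and let $d\in D^+$ be nonzero. The orbit
relation of the shift on $\{0,1\}^\NN$ has a topology, inducing the usual one on the unit
space, in which it is an amenable principal ample groupoid whose $C^*$-algebra is the unital
UCT Kirchberg algebra with $K$-theory $(D,d,\{0\})$.
\end{cor}
\begin{proof}
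By Theorem~\ref{thm:kirchberg}, it suffices to show that the model $\Gg$ constructed in
\cite[Theorem~6.1]{BCSS} has finite dynamic asymptotic dimension. It is the restriction of a
twisted product $H_\infty\times_{c,\alpha}\widetilde G$ to a compact open set
$H_\infty^{(0)}\times V$. Here $H_\infty$ is the groupoid of $\OO_\infty$, with its canonical
cocycle $c$ and basic bisections $Z(\mu,\nu)$. The groupoid $\widetilde G$ is the stabilised
path groupoid of a Bratteli diagram, and $\alpha$ comes from an automorphism of the diagram
that fixes its vertices and acts freely on its infinite paths. The element $(h,g)$ has range
$(r(h),r(g))$ and source $(s(h),\alpha^{c(h)}(s(g)))$.

Let $K\subseteq\Gg$ be compact, open and symmetric. Choose $n$ such that the paths in $V$
start at or before level $n$, and $r(g)$ and $s(g)$ agree beyond level $n$ for all
$(h,g)\in K$. Let $Y$ be the compact space of paths from level $n$, and let
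$\pi:\Gg^{(0)}\to Y$ record the part of the path beyond that level. Then
$\pi(s(h,g))=\alpha^{c(h)}(\pi(r(h,g)))$ on $K$.

The free action of $\ZZ$ on $Y$ has dynamic asymptotic dimension at most $1$
\cite[Theorem~1.3]{CJMST}. So there is a clopen partition $Y_0,Y_1$ of $Y$ such that $c$ is
bounded on the subgroupoid generated by each $K|\pi^{-1}(Y_i)$.

The first coordinates of $K$ lie in finitely many sets $Z(\mu_j,\nu_j)$. A nonempty product of
these has the form $Z(\mu,\nu)$, where $\mu$ and $\nu$ use only letters from the $\mu_j$ and
$\nu_j$, and their lengths are bounded in terms of the values of $c$ on the partial products.
So the first coordinates of our subgroupoids lie in a compact set. Their second coordinates
join points of a finite union of sets $\alpha^j(V)$ that agree beyond level $n$, so they also
lie in a compact set. Thus $\Gg$ has dynamic asymptotic dimension at most $1$.
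\end{proof}

\end{document}
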